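# The spin-summed superstring measure vanishes in every genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, in every genus, the chiral superstring measure vanishes pointwise after integration over the odd moduli and summation over even spin structures. The odd integration keeps three rows of the super period matrix fixed. This was known in genus 2 and 3. For genus at most 10 we also prove that the type II vacuum integral is exactly zero for every cutoff that is a function of the super period matrix. The proof applies the residue theorem on a moduli space of supercurves with two Ramond punctures that may collide.

## 1. Introduction

Jaskólski [J] names the global structure of supermoduli, and the structures induced on them, as the typical problem that physics poses to supergeometry. The central such structure is the superstring measure, and a basic prediction is that its sum over spin structures vanishes. As in [J], we work with distributions, which push forward along maps. We use none of the results of [J].

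Fix $g\ge2$. Let $\mathcal T$ be Torelli space, which parametrizes curves with a symplectic homology basis, and let $\Omega:\mathcal T\to\mathfrak H_g$ be the period map. For each even spin structure $\varepsilon$, let $\mathfrak T_\varepsilon$ be the corresponding moduli superorbifold of marked super Riemann surfaces. Its underlying space is $\mathcal T$.

Off the theta-null divisor there are holomorphic superdifferentials $\phi_1,\dots,\phi_g$ with normalized $A$-periods. Their $B$-periods form the super period matrix $\hat\Omega_\varepsilon$. The super Mumford isomorphism $\Psi$ of [V] gives a holomorphic Berezinian volume form, the *chiral measure*
$$\psi_\varepsilon=\Psi\big((\phi_1\wedge\dots\wedge\phi_g)^{5}\big).$$
Since $\Psi$ is defined on the connected unmarked even moduli stack, the relative signs of the $\psi_\varepsilon$ (the GSO phases) are fixed.

### Previous results

- In genus 2, $\hat\Omega_\varepsilon$ defines a projection $\mathrm{pr}_\varepsilon:\mathfrak T_\varepsilon\to\mathcal T$. D'Hoker and Phong [DP] showed that $\sum_\varepsilon \mathrm{pr}_{\varepsilon*}\psi_\varepsilon=0$.
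- In genus 3 the same holds off the hyperelliptic locus, along which individual terms have poles. This is due to Witten [W3] and to Dunin-Barkowski, Fedorov and Sleptsov [DFS].
- For $g\ge4$ the super period matrix does not define a projection [CV, FKP1], and Witten [W3] notes that possible poles obstruct his argument. There are physical arguments that the integrated amplitude vanishes [Ma, W1], but I know of no vanishing theorem for these measures.
- No global holomorphic projection exists for $g\ge3$ [DW, CDN].
- The type II measure is regular across the theta-null divisor. This is due to Felder, Kazhdan and Polishchuk for $g\le11$ and to Deligne in general [FKP1, FKP3]. Donagi [D] treats punctures.

### New results

**Theorem A.** *Let $g\ge2$ and let $V\subset\mathbb C^g$ have dimension $\min(3,g)$. Over the complement $\mathcal T_V$ of a proper analytic subset of $\mathcal T$, each $\mathfrak T_\varepsilon$ has a unique holomorphic projection with $\mathrm{pr}_\varepsilon^*(\Omega|_V)=\hat\Omega_\varepsilon|_V$, and*
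$$\sum_\varepsilon \mathrm{pr}_{\varepsilon*}\psi_\varepsilon=0 .$$
*More generally, $\sum_\varepsilon \mathrm{pr}_{\varepsilon*}\big(G(\hat\Omega_\varepsilon)\psi_\varepsilon\big)=0$ in each of two cases:*

1. *$G$ is an entire function of $\Omega a_1,\dots,\Omega a_5$, where $a_1,\dots,a_5\in\mathbb C^g$ are vectors whose span contains $V$;*
2. *$g\le10$ and $G$ is any holomorphic function on $\mathfrak H_g$.*

For $g=2,3$ these are the projections used in the works above.

Case 1 covers all loop momenta $p^1,\dots,p^{10}\in\mathbb C^g$. Indeed, with $a_k=p^{2k-1}+ip^{2k}$,
$$\sum_{m=1}^{10} p^m\cdot\hat\Omega p^m=\sum_{k=1}^5(p^{2k-1}-ip^{2k})\cdot\hat\Omega a_k .$$
Choose $V$ inside the span of the $a_k$, enlarging that span if it is too small. Then the spin sum of the chiral integrands $\psi_\varepsilon\exp(\pi i\sum p^m\cdot\hat\Omega_\varepsilon p^m)$ vanishes pointwise after the odd integration, for every genus and every $p$.

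The type II measure [FKP3, §2.1] is
$$\mu=\psi_\varepsilon\,\tilde\psi_{\varepsilon'}\,\det(\hat\Omega_\varepsilon-\tilde\Omega_{\varepsilon'})^{-5},$$
where tildes denote the complex conjugate objects. It is integrated along the *quasidiagonal*, whose points are curves with two even spin structures. Let $\mathcal A_g^\circ\subset\mathcal A_g$ be the orbifold of indecomposable principally polarized abelian varieties.

**Theorem B.** *Let $2\le g\le10$ and $h\in C_c^\infty(\mathcal A_g^\circ)$. Then $h(\hat\Omega,\tilde\Omega)\mu$ is smooth and compactly supported on the quasidiagonal, and*
$$\int h(\hat\Omega,\tilde\Omega)\,\mu=0 .$$

One can take $h=1$ near any compact subset of $\mathcal M_g$. The hyperelliptic and theta-null loci are included in the integral.

Both theorems follow from one identity. Call $F\in C^\infty(\mathfrak H_g)$ *admissible* if $g\le10$, or if $F$ is a smooth function of $\Omega a_1,\dots,\Omega a_5$ for some five vectors $a_k$. We may take all $a_k$ nonzero. We define $F(\hat\Omega,\bar\Omega)$ by finite Taylor expansion in the holomorphic argument.

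**Theorem C.** *Let $U\subset\mathcal T$ be open, let $\eta$ be a holomorphic $(3g-3)$-form on $U$, and let $F$ be admissible with $U\cap\Omega^{-1}(\operatorname{supp}F)$ compact. Then each $\psi_\varepsilon F(\hat\Omega_\varepsilon,\bar\Omega)$ extends smoothly across the theta-null divisor, and*
$$\sum_\varepsilon\int_{\mathfrak T_\varepsilon|_U}\psi_\varepsilon\,F(\hat\Omega_\varepsilon,\bar\Omega)\,\bar\eta=0 .$$

**Scope.** These results concern smooth curves and even spin structures. I do not compare period cutoffs with the gluing-parameter cutoffs of [W1], and I do not prove that the fully integrated amplitude vanishes in that regularization. For $g>10$ the projection used at loop momentum $p$ depends on $p$.

**Method.** The idea of inserting two spin fields and summing residues comes from [Ma, W3]. Constraints at Ramond punctures appear in [W2, D]. Here we let the punctures collide on a *smooth* supercurve. On the resulting moduli space we construct a volume form whose only pole is a simple pole along the even collisions. Its residues are the terms of Theorem C.

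## 2. Standard tools

We work with complex analytic supermanifolds. A *curve* $\pi:X\to S$ is a proper submersion of relative dimension $1|1$ with connected fibres of genus $g$. Its relative Berezinian sheaf is $\omega$, and $w=\Pi\omega$ has rank $1|0$.

### 2.1 Berezinians of cohomology

Put $\lambda(\mathcal F)=\operatorname{Ber}R\pi_*\mathcal F$ and $\lambda=\lambda(\mathcal O_X)$. We use the following standard facts [V, FKP2].

- The functor $\lambda(\cdot)$ commutes with base change and is multiplicative in exact sequences.
- One has $\lambda(\Pi\mathcal F)=\lambda(\mathcal F)^{-1}$.
- Serre duality gives $\lambda(\omega)=\lambda$.

We suppress parity shifts of line bundles on $S$. Sign conventions and the degrees of auxiliary divisors are fixed once and for all. Reordering signs depend only on ranks, and their values will not be needed.

We recall Voronov's construction, which applies to every curve. Let $Z\subset X$ be a divisor given in local coordinates $(z,\theta)$ by a monic polynomial in $z$. Multiplication by an even unit $u_0(z)+\theta u_1(z)$ on $\pi_*\mathcal O_Z$ is block triangular, with equal even and odd diagonal blocks. Its Berezinian is therefore 1. Hence all trivializations along $Z$ of a rank $1|0$ bundle $\mathcal L$ give the same isomorphism
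$$\lambda(\mathcal L|_Z)\cong\lambda(\mathcal O_Z).\tag{1}$$

Locally on $S$, choose an even meromorphic section $\nu$ of $w$ with simple zeros $Z_+$ and simple poles $Z_-$. Multiplication by $\nu$, together with (1), gives
$$\lambda(w^{j+1})\lambda(w^j)^{-1}\cong\lambda(\mathcal O_{Z_+})\lambda(\mathcal O_{Z_-})^{-1}\qquad(j\in\mathbb Z).\tag{2}$$

The resulting isomorphism between the left sides for $j$ and $j'$ does not depend on $\nu$. To see this, match the trivializations in (1) by a meromorphic section $\nu'$ of $w^{j'-j}$ with simple zeros and poles away from $Z_\pm$. The isomorphism then comes from the commuting square of multiplications by $\nu$ and $\nu'$. This description is symmetric in the two sections and independent of $\nu'$, so it is independent of $\nu$.

Since $\lambda(w)=\lambda^{-1}$, we obtain a canonical isomorphism
$$M_X:\lambda^5\xrightarrow{\ \sim\ }\lambda(w^{-2}).$$
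On a super Riemann surface, $w^{-2}$ is the sheaf of superconformal vector fields. Thus $\lambda(w^{-2})=\omega_{\mathfrak T_\varepsilon}$, and $M_X$ is $\Psi$.

### 2.2 Periods

On a super Riemann surface there is an exact sequence
$$0\to\pi^{-1}\mathcal O_S\to\mathcal O_X\xrightarrow{\ \delta\ }\omega\to0 .$$
Its first connecting map takes periods, and its second is the Serre trace up to normalization [FKP1]. This gives the following fact.

**(P)** For $\alpha\in\pi_*\omega$ and $\gamma\in H^1(C,\mathbb C)$, the Serre pairing of $\alpha$ with the image of $\gamma$ in $R^1\pi_*\mathcal O_X$ is a universal nonzero constant times the period of $\alpha$ over the cycle dual to $\gamma$.

### 2.3 Integration

Let $Y$ be a complex superorbifold of even dimension $m$, with local coordinates $(y|\xi)$. Smooth functions are locally elements of $C^\infty(y,\bar y)[\xi]$, where $\bar y$ transforms as on the reduced space. In particular, antiholomorphic forms on the reduced space are smooth forms on $Y$.

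Compactly supported $\omega_Y$-valued $(0,m)$-forms have a Berezin integral. Stokes' theorem and fibre integration hold. All our marked moduli spaces have isotropy group $\{\pm1\}$ at every point, and we omit the common factor $1/2$.

**Lemma 1.** *Let $\Delta\subset Y$ be a smooth divisor. If $\tau$ is a compactly supported, smooth, $\bar\partial$-closed $(0,m-1)$-form with values in $\omega_Y(\Delta)$, then $\int_\Delta\operatorname{Res}\tau=0$.*

*Proof.* In a chart where $\Delta$ is a coordinate hyperplane $s=0$, regard $\tau$ as a current, using the locally integrable function $1/s$.

This does not depend on the chart. A change of such charts is an ordinary change of coordinates composed with the exponential of a nilpotent holomorphic vector field tangent to $\Delta$. For such fields the pointwise and distributional derivatives agree, because $s\partial_s(1/s)=-1/s$ as distributions.

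By Cauchy's formula, $\bar\partial$ of this current is $\pm2\pi i\operatorname{Res}\tau$, supported on $\Delta$. Pair it with the constant function 1. ∎

## 3. Two Ramond punctures that may collide

An *R-curve* is a curve $X\to S$ with a rank $0|1$ subbundle $\mathcal D\subset T_{X/S}$ such that the map
$$\mathcal D^{\otimes2}\to\mathcal N:=T_{X/S}/\mathcal D,\qquad D\otimes D\mapsto D^2,$$
has exactly two zeros, counted with multiplicity, on each reduced fibre. Let $R$ be its zero divisor.

**Lemma 2.** *Locally there are coordinates in which $\mathcal D$ is generated by*
$$D=\partial_\theta+f(z)\theta\partial_z,\qquad f=1,\quad f=z,\quad\text{or}\quad f=z^2-s,$$
*where $s$ is an even function on $S$.*

*Proof.* Start with a generator $\partial_\theta+(\gamma(z)+\theta f_1(z))\partial_z$. Replacing $z$ by $z-\theta\gamma(z)$ gives the form $\partial_\theta+\theta f_2(z)\partial_z$. By Weierstrass preparation, $f_2=v^2f$ with $v(z)$ a unit and $f$ monic of degree at most 2. Replace $\theta$ by $v\theta$, divide $D$ by $v$, and translate $z$. ∎

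In these coordinates $R=\{f=0\}$. From $\omega^{-1}=\mathcal N\otimes\mathcal D^{-1}$ and $\mathcal D^2=\mathcal N(-R)$ we get
$$\mathcal D^{-1}=\omega(R),\qquad \mathcal N=w^{-2}(-R).$$
Write $e=[dz|d\theta]$. Restricting $du$ to $\mathcal D$ defines a derivation
$$\delta:\mathcal O_X\to\omega(R),\qquad \delta u=f^{-1}Du\cdot e .$$
Off $R$, the curve is a super Riemann surface and $\delta$ is the usual derivation.

Over an even base, $\mathcal O_X=\mathcal O_C\oplus\Pi L$. An R-curve is then an ordinary curve $C$, an effective divisor $R$ of degree 2, and a line bundle with an isomorphism $L^2\cong K_C(R)$.

**Proposition 3.** *R-curves with a symplectic homology basis form a connected complex superorbifold $\mathfrak R$ of dimension $3g-1\,|\,2g-1$. Its underlying space $|\mathfrak R|$ is an unramified cover of degree $2^{2g}$ of the relative symmetric square of the universal curve over $\mathcal T$. In particular, $|\mathfrak R|\to\mathcal T$ is proper. There is a canonical isomorphism*
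$$\Psi_{\mathfrak R}:\lambda^5\xrightarrow{\ \sim\ }\omega_{\mathfrak R},$$
*independent of the homology basis.*

*Proof.* The description of $|\mathfrak R|$ follows from the case of an even base. Its fibre over $C$ is the pullback of the doubling map of the Jacobian along the Abel–Jacobi map of $\operatorname{Sym}^2C$. This is connected, because the Abel–Jacobi map is surjective on $H_1$.

No integrability condition is imposed on $\mathcal D$. So infinitesimal automorphisms, deformations and obstructions are given by $\mathbb H^0,\mathbb H^1,\mathbb H^2$ of the complex
$$[\,T_{X/S}\to\mathcal Hom(\mathcal D,\mathcal N)\,],\qquad v\mapsto[v,\cdot\,].$$
Dividing by the acyclic subcomplex $[\mathcal D\to\mathcal Hom(\mathcal D,\mathcal D^2)]$ leaves
$$\mathcal K=[\,\mathcal N\to\omega^{-1}|_R\,],\qquad (h_0+\theta h_1)\partial_z\mapsto \theta f'h_0-h_1\bmod f.\tag{3}$$
At a point, the even part of $\mathcal K$ is $[T_C\to\mathcal O_R(R)]$, the deformation complex of $(C,R)$. The odd part is quasi-isomorphic to $L^{-1}$, which has degree $-g$. Hence $\mathbb H^0=\mathbb H^2=0$, and $\mathbb H^1$ has the stated dimension, including at collisions.

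Charts are now obtained as in [LR]. Start with the classical universal family over a ball $B$. Extend it to $B\times\mathbb C^{0|2g-1}$ modulo successive powers of the ideal of odd functions. At the first step use the tautological odd class. The later steps are unobstructed because $B$ is Stein and $\mathbb H^2=0$. The Kodaira–Spencer map of the resulting family is an isomorphism.

For any other family, the classifying map on the reduced base therefore lifts uniquely through the same successive powers. The isomorphism of families also lifts uniquely, since $\mathbb H^0=0$. So the charts are locally universal and glue to $\mathfrak R$, with $T_{\mathfrak R}=R^1\pi_*\mathcal K$.

Finally, (1) applied to $R$ gives
$$\omega_{\mathfrak R}=\lambda(\mathcal K)=\lambda(\mathcal N)\lambda(w^{-1}|_R)\cong\lambda(\mathcal N)\lambda(w^{-2}|_R)=\lambda(w^{-2}).\tag{4}$$
Combine this with $M_X$. ∎

## 4. A line bundle whose fourth power detects collisions

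For a function $u=u_0+\theta u_1$ near $R$, put $r(u)=\delta u|_R$. In the frame $e/f$ this is $u_1\bmod f$. The image of $r$ is thus a bundle $\Pi E$ on $\mathfrak R$, where $E$ has rank $2|0$. Locally, $E$ is the sum of the modules $\mathcal O_S[z]/(f)$ over the points of $R$.

The expression $\operatorname{Res}_R(u\,\delta v)$ depends only on $r(u)$ and $r(v)$. It defines a canonical symmetric form on $E$, given in coordinates by
$$\langle u_1,v_1\rangle=\sum\operatorname{Res}\frac{u_1v_1\,dz}{f}.$$
This form is nondegenerate everywhere. For $f=z^2-s$, the classes $[1]$ and $[z]$ are isotropic and $\langle[1],[z]\rangle=1$. Locally, therefore, $E$ has exactly two isotropic line subbundles.

At a collision $R=2x$, the bundle $L(-x)$ is a theta characteristic. Call the collision *even* or *odd* according to its parity.

**Lemma 4.** *There is a canonical isotropic line subbundle $\ell\subset E$ on all of $\mathfrak R$. It is spanned by $[z]$ near even collisions and by $[1]$ near odd ones.*

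*Proof.* We use Mumford's parity argument [Mu]. At a point, $E=H^0(L|_R)$. For an isotropic line $l\subset E$, put
$$H_l=\{u\in H^0(L):u|_R\in l\}.$$
Choose a reduced divisor $N$ of large degree $d$, disjoint from $R$. The sum of residues is a nondegenerate form on the space $H^0(L(N)/L(-N))\oplus E$, of dimension $2d+2$.

The subspaces $H^0(L(N))$ and $H^0(L/L(-N))\oplus l$ are maximal isotropic, the first by the residue theorem. They intersect in $H_l$. Hence $\dim H_l\bmod2$ is locally constant. The two choices of $l$ give maximal isotropic subspaces meeting in codimension one, so they give opposite parities.

Let $\ell$ be the line with $\dim H_\ell$ even. At a collision, $H_{\langle[z]\rangle}=H^0(L(-x))$, which proves the last assertion. ∎

Away from collisions, $E=E_1\oplus E_2$ orthogonally, with one summand for each puncture. Let $t$ be a generator of $\ell$ whose $E_1$-component has square 1. It is unique up to sign, and exchanging the punctures multiplies it by $\pm i$. Hence
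$$\rho=t^{\otimes4}$$
is a canonical generator of $\ell^4$ away from collisions.

Near a collision, write $s=q^2$. Then
$$\langle u,v\rangle=\frac{u(q)v(q)-u(-q)v(-q)}{2q}.$$
So $t=\sqrt{2/q}\,[z]$ or $t=\sqrt{2q}\,[1]$, and
$$\rho=\frac4s\,[z]^{4}\ \text{ near even collisions},\qquad \rho=4s\,[1]^4\ \text{ near odd collisions}.\tag{5}$$

Let $\Delta$ be the polar divisor of $\rho$. Up to a unit, $s$ reduces to the discriminant of $R$, which is a local coordinate on $\operatorname{Sym}^2C$. Thus $\Delta$ is smooth, it consists of the even collisions, and $\rho\in H^0(\mathfrak R,\ell^4(\Delta))$.

## 5. Periods and the absence of other poles

Locally on $\mathfrak R$, choose a relative divisor $N$ of large degree $d$, disjoint from $R$. Let $\mathcal P$ be the sheaf of multivalued functions on $X$ with poles bounded by $N$ and constant additive monodromy, modulo constants. Since $R^1\pi_*\mathcal O(N)=0$, it is a vector bundle, with an exact sequence
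$$0\to\pi_*\mathcal O(N)/\mathcal O_S\to\mathcal P\xrightarrow{(A,B)}\mathcal O_S^{2g}\to0 .\tag{6}$$
Here $A$ and $B$ are the monodromies along the marked cycles.

Let $\mathcal Q=\pi_*(\mathcal O(N)/\mathcal O)$, and define
$$\Phi:\mathcal P\to\mathcal O_S^g\oplus\mathcal Q\oplus\Pi(E/\ell),\qquad u\mapsto\big(A(u),\ \text{principal parts of }u,\ r(u)\bmod\ell\big).$$
Both sides have rank $d+g\,|\,d+1$.

On every fibre the even part of $\Phi$ is invertible, because a differential of the second kind is determined by its $A$-periods and principal parts. The odd part has kernel $H_\ell$. So $\Phi$ is invertible at even collisions with $h^0(L(-x))=0$, and hence on a dense open subset of $\mathfrak R$.

By (6), $\operatorname{Ber}\mathcal P\otimes\operatorname{Ber}\mathcal Q^{-1}=\lambda$. The form on $E$ gives $E/\ell=\ell^{-1}$. For $a\in\mathbb C^g$, define the meromorphic objects
$$\Theta=\operatorname{Ber}(\Phi)^{-1}\in\lambda\otimes\ell^{-1},\qquad u_a=\Phi^{-1}(a,0,0),\qquad\hat\Omega a=B(u_a).$$
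Enlarging $N$ adds an identity block to a block triangular form of $\Phi$, so these objects are defined globally on $\mathfrak R$. Note that $r(u_a)$ takes values in $\ell$.

The matrix $\hat\Omega$ is symmetric (compare [W3]). Indeed, integrating $u_a\,\delta u_b$ around the surface cut along the marked cycles gives
$$a\cdot\hat\Omega b-b\cdot\hat\Omega a=\pm2\pi i\,\langle r(u_a),r(u_b)\rangle=0 .$$

The same construction applies on $\mathfrak T_\varepsilon$, with $E=0$. There
$$\delta u_a=\sum_I a_I\phi_I,\qquad\hat\Omega=\hat\Omega_\varepsilon,\qquad\Theta=c_0\,\phi_1\wedge\dots\wedge\phi_g,\tag{7}$$
with a universal constant $c_0\neq0$. For the last formula, note that off the theta-null divisor $\mathcal P\to\mathcal Q$ is onto with kernel $\pi_*\omega$. By (P), the identification $\det\pi_*\omega=\lambda$ coming from (6) is a constant multiple of Serre duality.

The next lemma is a variant of Deligne's regularity argument [FKP3, §2.2].

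**Lemma 5.** *The product of $\Theta$ with any polynomial in the coordinates of a single $u_a$ is holomorphic.*

*Proof.* Holomorphic row and column operations bring $\Phi$ to the form $\operatorname{diag}(1,M)$, where $M$ is a square matrix of even functions acting on the odd basis vectors. Then $\Theta=\det M$.

The even coordinates of $u_a$ are holomorphic. Its odd coordinates are $\xi=M^{-1}\zeta$, with $\zeta$ odd and holomorphic. Since the $\zeta_j$ anticommute, each product $\xi_{i_1}\cdots\xi_{i_k}$ is a holomorphic combination of $k\times k$ minors of $M^{-1}$. By Jacobi's identity, $\det M$ times such a minor is, up to sign, a complementary minor of $M$. ∎

**Proposition 6.** *Suppose that $G$ is a polynomial in $\Omega a_1,\dots,\Omega a_5$ and $a=a_5$, or that $g\le10$ and the polynomial $G(\Omega)$ and the vector $a$ are arbitrary. Then $\Theta^5\,r(u_a)\,G(\hat\Omega)$ is holomorphic on $\mathfrak R$, and $\psi_\varepsilon G(\hat\Omega_\varepsilon)$ is holomorphic on $\mathfrak T_\varepsilon$.*

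*Proof.* In the first case, each monomial of $r(u_{a_5})G(\hat\Omega)$ is a product of five factors, the $k$-th being a polynomial in the coordinates of $u_{a_k}$. Give one copy of $\Theta$ to each factor and apply Lemma 5.

Now let $g\le10$, and let $Q$ be a nondegenerate symmetric matrix. A sum of at most ten squares is a sum of five products, so we can write
$$Q=\sum_{k=1}^5(a_kb_k^T+b_ka_k^T),\qquad a_5\ne0 .$$
The first case applies to $G=\operatorname{tr}(Q\Omega)^m$ and $a=a_5$.

The set of possible $a_5$ is stable under the orthogonal group of $Q$, so it spans $\mathbb C^g$. Since $r(u_a)$ is linear in $a$, the claim holds for this $G$ and all $a$. As $Q$ and $m$ vary, these $G$ span all polynomials.

On $\mathfrak T_\varepsilon$, use the same argument without the factor $r(u_a)$. ∎

## 6. The residue along $\Delta$

Over $\Delta$ we have $D=\partial_\theta+z^2\theta\partial_z$ near $R$, and $\ell=\langle[z]\rangle$. Define a curve $X'$ with the same underlying space as $X$ by
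$$\mathcal O_{X'}=\{u\in\mathcal O_X:r(u)\in\ell\}.$$
It has coordinates $z$ and $\theta'=z\theta$, in which $D=z(\partial_{\theta'}+\theta'\partial_z)$. So $X'$ is a super Riemann surface with even spin structure.

The conductor ideal $I=z\mathcal O_X=(z,\theta')$ defines a section $x$ of $X'$. Conversely, $X$ is recovered from $(X',x)$ by $\mathcal O_X=\mathcal End(I)$, which adjoins $\theta'/z$. This is the blow-up of [DW]. Hence
$$\Delta=\bigsqcup_\varepsilon\mathfrak X_\varepsilon,\qquad\omega_\Delta=\omega_{\mathfrak T_\varepsilon}\otimes x^*\omega_{X'}\ \text{ on }\mathfrak X_\varepsilon,$$
where $\mathfrak X_\varepsilon\to\mathfrak T_\varepsilon$ is the universal curve and $\omega_{X'}$ is the relative Berezinian sheaf.

There are canonical identifications
$$(\lambda\otimes\ell^{-1})|_\Delta=\lambda(\mathcal O_{X'}),\qquad \ell|_\Delta=x^*\omega_{X'}.\tag{8}$$
The first comes from $0\to\mathcal O_{X'}\to\mathcal O_X\to\Pi(E/\ell)\to0$. The second sends $r(u)$ to $x^*\delta u$ for $u\in\mathcal O_{X'}$. In coordinates it sends $[z]$ to $e'=[dz|d\theta']=z^{-1}e$.

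**Proposition 7.** *There is a constant $c\ne0$, the same for all $\varepsilon$, such that*
$$\operatorname{Res}_\Delta\Psi_{\mathfrak R}(\vartheta^5\rho\,y)=c\,\Psi(\vartheta|_\Delta^{5})\otimes y|_\Delta$$
*for all local holomorphic sections $\vartheta$ of $\lambda\otimes\ell^{-1}$ and $y$ of $\ell$.*

*Proof.* By (5), the formula holds with $c$ an invertible function on $\Delta$. None of the constructions in it uses the homology basis, so $c$ is invariant under $\mathrm{Sp}(2g,\mathbb Z)$. This group permutes the connected components $\mathfrak X_\varepsilon$ transitively. It remains to prove that $c$ is locally constant, including in the odd directions.

Work over a small chart $S$ of $\Delta$, with fixed normal coordinates. Let $\Lambda^j(k,l)$ be the sheaf that equals $w^j$ away from $x$ and whose sections near $x$ are
$$\big(z^ku_0(z)+z^l\theta u_1(z)\big)e^j,\qquad u_0,u_1\text{ holomorphic}.$$
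Then
$$w_X^j=\Lambda^j(0,0),\qquad w_{X'}^j=\Lambda^j(-j,1-j).$$
A quotient of two nested such lattices has a monomial basis. For fixed $j$, these bases identify all the lines $\lambda(\Lambda^j(k,l))$, transitively up to sign. Call any nonzero constant multiple of such an identification *standard*. In the frame $[z]$, the first map in (8) is standard.

*Step 1: $M_X$ and $M_{X'}$ agree up to a constant under the standard identifications.*

We check the two ingredients of §2.1. For Serre duality, compute cohomology using a disc around $x$ and the complement of $x$. On both curves the duality is given by the same residue pairing. The quotients $\mathcal O_X/\mathcal O_{X'}$ and $\omega_{X'}/\omega_X$ have the dual monomial bases $\theta$ and $z^{-1}e$. So the two dualities correspond.

For (2), choose $\nu$ congruent to $e$ modulo a high power of $z$. Its divisor $Z=Z_+-Z_-$ on $X$ avoids $x$. For the finitely many lattices involved, multiplication by $\nu$ gives isomorphisms
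$$\Lambda^j(k,l)(Z)\to\Lambda^{j+1}(k,l)$$
that preserve the monomial bases of quotients.

On $X'$, the section $\nu$ has the additional simple zero $\{z=0\}$. Its contribution to (2) is trivialized by the basis $1,\theta'$. For every $j$, this corresponds to the monomial basis $z^{-j-1}e^j,\ z^{-j}\theta e^j$. The contributions of $Z$ are identical on the two curves. This proves Step 1.

*Step 2: under (4), the map $\sigma\mapsto\operatorname{Res}_\Delta(\sigma/s)$ is a standard map $\lambda(w_X^{-2})\to\lambda(w_{X'}^{-2})$, tensored with $e'$.*

For $f=z^2$, the complex (3) gives an exact sequence
$$0\to\mathcal V\to\mathcal N\to\omega^{-1}|_R\to\mathcal O_S\,\theta\to0,\tag{9}$$
where $\mathcal N=\Lambda^{-2}(2,2)$ and $\mathcal V=\Lambda^{-2}(3,4)=z\,w_{X'}^{-2}$. Thus $\mathcal V$ is the sheaf of superconformal vector fields on $X'$ that vanish at $x$:
$$0\to\mathcal V\to w_{X'}^{-2}\to x^*T_{X'/S}\to0.\tag{10}$$

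Lift a tangent vector $v$ of $\mathfrak R$ near $x$ by keeping $z$ and $\theta$ fixed. Then $[v,D]=-v(s)\theta\partial_z$. So the map $T_{\mathfrak R}|_\Delta=R^1\pi_*\mathcal K\to\mathcal O_S\theta$ is $-ds$, and $T_\Delta=R^1\pi_*\mathcal V$.

If $v$ is tangent to $\Delta$, the same lift is superconformal on $X'$ and preserves $x$. The Kodaira–Spencer cocycles of $X$ and $(X',x)$ therefore coincide. It follows that the residue map is induced, up to sign, by (9), and that $\omega_\Delta=\omega_{\mathfrak T_\varepsilon}\otimes x^*\omega_{X'}$ is induced by (10).

The maps on finite-rank quotients in (9) and (10) have constant matrices in monomial bases. So do those in (4), when (1) is computed with the frame $e$. This proves Step 2.

Since $\rho=4[z]^4/s$, the two steps show that $c$ is locally constant. ∎

Over $\Delta$, the bundle $\mathcal P$ for $X'$ is the kernel of $\mathcal P\to\Pi(E/\ell)$. So $\Phi$ is block triangular, with diagonal blocks the corresponding map for $X'$ and the identity of $\Pi(E/\ell)$. By (7) and (8), on $\mathfrak X_\varepsilon$ off the theta-null divisor,
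$$\Theta|_\Delta=c_1\,\phi_1\wedge\dots\wedge\phi_g,\qquad\hat\Omega|_\Delta=\hat\Omega_\varepsilon,\qquad r(u_a)|_\Delta=\sum_Ia_I\phi_I,\tag{11}$$
where $c_1\ne0$ is independent of $\varepsilon$.

## 7. Proofs of the theorems

### Proof of Theorem C

Take $a=a_5$ if $g>10$, and any $a\ne0$ otherwise. In a chart, $F(\hat\Omega,\bar\Omega)$ is a finite sum of smooth functions times polynomials $G(\hat\Omega)$ of the kind allowed in Proposition 6. This proves the smoothness assertion. It also shows that
$$\sigma=\Psi_{\mathfrak R}\big(\Theta^5\,\rho\;r(u_a)\big)\,F(\hat\Omega,\bar\Omega)$$
is a smooth section of $\omega_{\mathfrak R}(\Delta)$. The powers of $\ell$ cancel because $-5+4+1=0$.

Choose $I$ with $a_I\ne0$. The homology basis identifies every Jacobian with a fixed real torus. So $(C,R,L)\mapsto\mathcal O((g-1)R)\otimes K_C^{-1}$ defines a continuous map from $|\mathfrak R|$ to that torus. On each fibre $C$ of each $\mathfrak X_\varepsilon$, it induces multiplication by $2g-2$ on $H_1$. Hence there is a class $\gamma\in H^1(|\mathfrak R|,\mathbb C)$ whose restriction to every such fibre is dual to the $I$-th $A$-cycle.

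Let $\kappa$ be a $\bar\partial$-closed $(0,1)$-form representing the image of $\gamma$ in $H^1(\mathfrak R,\mathcal O)$. On $\mathfrak R|_U$, put
$$\tau=\sigma\,\bar\eta\wedge\kappa .$$
Here $\bar\eta$ and $\bar\Omega$ are pulled back along the map of reduced spaces $|\mathfrak R|\to\mathcal T$. No forgetful map of supermoduli spaces is needed.

The form $\tau$ has type $(0,3g-2)$. It has compact support because $|\mathfrak R|\to\mathcal T$ is proper. It is $\bar\partial$-closed, because $\bar\partial F(\hat\Omega,\bar\Omega)$ is a combination of the forms $d\bar\Omega_{JK}$, and $d\bar\Omega_{JK}\wedge\bar\eta=0$. Lemma 1 gives
$$\sum_\varepsilon\int_{\mathfrak X_\varepsilon|_U}\operatorname{Res}\tau=0 .$$

By Proposition 7 and (11), off the theta-null divisor,
$$\operatorname{Res}\tau=c_2\;\psi_\varepsilon F(\hat\Omega_\varepsilon,\bar\Omega)\,\bar\eta\cdot\Big(\sum_Ja_J\phi_J\Big)\wedge\kappa ,$$
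with $c_2\ne0$ independent of $\varepsilon$. Integrate along the fibres of $\mathfrak X_\varepsilon\to\mathfrak T_\varepsilon$. By (P), the result is
$$c_3\,a_I\,\psi_\varepsilon F(\hat\Omega_\varepsilon,\bar\Omega)\,\bar\eta ,$$
again with $c_3\ne0$ independent of $\varepsilon$. Both this expression and the fibre integral are smooth, so they also agree on the theta-null divisor. Dividing by $c_3a_I$ proves the theorem. ∎

### Proof of Theorem A

The restrictions to $V$ of symmetric matrices form a vector space $W$ of dimension $3g-3$. By Rauch's variational formula, $b=\Omega|_V:\mathcal T\to W$ is a local isomorphism exactly where $V\cdot H^0(K_C)=H^0(K_C^2)$. Here the normalized differentials identify $\mathbb C^g$ with $H^0(K_C)$.

This condition always holds for $g=2$. For $g\ge3$ we recall the classical argument. Take a nonhyperelliptic curve and a general effective divisor $Z$ of degree $g-2$. Then $|K_C(-Z)|$ is a base-point-free pencil, and the pencil trick gives
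$$H^0(K_C(-Z))\cdot H^0(K_C)=H^0(K_C^2(-Z)).$$
Adding a third differential with no zero on $Z$ generates all of $H^0(K_C^2)$. So the condition holds for a general 3-plane. Since $\mathrm{SL}_g(\mathbb Z)$ is Zariski dense in $\mathrm{SL}_g(\mathbb C)$, a change of homology basis makes it hold for the given $V$.

Let $\mathcal T_V$ be the set where $b$ is a local isomorphism and no even theta constant vanishes. There the unique projection is, locally, $\mathrm{pr}_\varepsilon=b^{-1}\circ(\hat\Omega_\varepsilon|_V)$.

Choose $U\subset\mathcal T_V$ on which $b$ is an open embedding, a nowhere vanishing $\eta$, and $\chi\in C_c^\infty(b(U))$. The function $F=\chi(\Omega|_V)G(\Omega)$ satisfies the hypotheses of Theorem C. Therefore
$$\int_U(\chi\circ b)\,\sum_\varepsilon\mathrm{pr}_{\varepsilon*}\big(G(\hat\Omega_\varepsilon)\psi_\varepsilon\big)\wedge\bar\eta=0 .$$
Since $\chi$ is arbitrary, the sum vanishes. ∎

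### Proof of Theorem B

Taylor expansion and Proposition 6, applied in both sets of variables, give smoothness. The Torelli map $\mathcal M_g\to\mathcal A_g^\circ$ is proper with finite fibres, so the support is compact.

By a partition of unity, we may assume that $h$ is the sum of the $\mathrm{Sp}(2g,\mathbb Z)$-translates of a function $h_0$ on $\mathfrak H_g$ with small compact support. We may also assume that $\Omega^{-1}(\operatorname{supp}h_0)$ is compact and lies in a finite disjoint union $U$ of coordinate balls.

Put $F=h_0\det(\Omega-\bar\Omega)^{-5}$. Up to a constant, the integral unfolds to
$$\sum_{\varepsilon,\varepsilon'}\int_U\psi_\varepsilon\tilde\psi_{\varepsilon'}F(\hat\Omega_\varepsilon,\tilde\Omega_{\varepsilon'}),$$
where both sets of odd variables are also integrated.

Fix $\varepsilon'$ and coordinates on $\mathfrak T_{\varepsilon'}|_U$. Expand in $\tilde\Omega_{\varepsilon'}-\bar\Omega$ and integrate over the conjugate odd variables. The integrand becomes a finite sum over multi-indices,
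$$\sum_\alpha\psi_\varepsilon\,\big(\partial_{\bar\Omega}^{\alpha}F\big)(\hat\Omega_\varepsilon,\bar\Omega)\,\bar\eta_{\alpha}.$$
The forms $\eta_\alpha$ do not depend on $\varepsilon$, and they are holomorphic on $U$ by Proposition 6. By Theorem C, the integral of each term vanishes after summation over $\varepsilon$. ∎
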